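\documentclass[letterpaper, DIV=11]{scrartcl}
\usepackage{amssymb, amsthm, mathtools}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}

\begin{document}
\title{\raggedright Wigner--Dyson Statistics in the\\ Quantum Random Energy Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\minisec{Abstract}
We prove that the quantum random energy model is quantum chaotic at low energies in its paramagnetic phase. The result holds for every transversal field above the critical one and for every multiplet of excited states up to a small positive energy density. The local eigenvalue statistics are those of the Gaussian orthogonal ensemble, and the eigenvectors have the participation ratio of Gaussian random waves. As the model is an Anderson model on the Hamming cube, this derives Wigner--Dyson statistics from diagonal disorder alone, at fixed coupling. The proof combines a Birman--Schwinger reduction with a universality theorem for a class of strongly correlated Gaussian matrices.
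\bigskip

\section{Introduction}

The quantum random energy model (QREM) is the simplest spin system in which a glass competes with quantum fluctuations. Its Hamiltonian acts on $\ell^2(\mathcal Q_N)$, $\mathcal Q_N=\{-1,1\}^N$, as
\begin{equation}
H:=\Gamma\,T+U,\qquad (T\psi)(\sigma):=-\sum_{j=1}^N\psi(F_j\sigma),\qquad U(\sigma):=\sqrt N\,g(\sigma).
\end{equation}
Here $F_j$ flips the $j$th spin, $\Gamma>0$ is the transversal field, and the $g(\sigma)$ are independent standard Gaussian variables. Thus $H$ is both a many-body Hamiltonian and an Anderson model on the Hamming cube.

Its thermodynamics is understood. Manai and Warzel \cite{MW20} proved Goldschmidt's formula \cite{Gold90} for the free energy. At zero temperature, a first-order transition at
$$\Gamma=\beta_c:=\sqrt{2\ln 2}$$
separates a glass from a quantum paramagnet.

Much of the interest in the model comes from a question which the free energy does not answer: is the system chaotic or many-body localized? The standard test is the statistics of eigenvalues on the scale of their spacing. One expects a Poisson process for localized states. For chaotic ones, one expects the statistics of the Gaussian orthogonal ensemble (GOE) \cite{BGS84}. Both behaviours are seen in numerical studies of the QREM \cite{LPS14,BLPS16,BFSTV21}.

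On the rigorous side, \cite{MW23} shows that for $\Gamma<\beta_c$ the lowest eigenvalues form a Poisson process. The same paper shows that for $\Gamma>\beta_c$ the low-energy spectrum consists of narrow multiplets, one for each eigenvalue of $T$. Their inner structure was not resolved. We show that it is the structure of the GOE.

\subsection{Main result}

The eigenvectors of $T$ are labelled by the subsets $S\subset\{1,\dots,N\}$:
$$\langle\sigma|S\rangle:=2^{-N/2}\sigma_S,\qquad \sigma_S:=\prod_{j\in S}\sigma_j,\qquad T|S\rangle=(2|S|-N)|S\rangle .$$
Let $\lambda_1\le\lambda_2\le\dots$ be the eigenvalues of $H$. The \emph{$k$th multiplet} consists of $\lambda_{n_k+1},\dots,\lambda_{n_k+D}$, where
$$n_k:=\sum_{j<k}\binom Nj,\qquad D:=\binom Nk .$$
We write $\varrho(e):=\frac1{2\pi}\sqrt{(4-e^2)_+}$ for the semicircle density. The point process $\mathrm{Sine}_1$ is the bulk limit of the GOE, normalized to unit density.

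\begin{theorem}\label{thm:main}
For every $\Gamma>\beta_c$ there is $\kappa>0$ with the following property. For any sequence $k=k(N)$ with $1\le k\le\kappa N$ there are non-random numbers
$$E_k=\Gamma(2k-N)+\mathcal O(1),\qquad w_k=(1+o(1))\sqrt{N D\,2^{-N}},$$
such that the rescaled eigenvalues $\mu_i:=(\lambda_{n_k+i}-E_k)/w_k$, $1\le i\le D$, satisfy the following as $N\to\infty$.
\begin{enumerate}
\item The measure $D^{-1}\sum_i\delta_{\mu_i}$ converges weakly in probability to the semicircle law.
\item For every $e\in(-2,2)$, the point process $\sum_i\delta_{D\varrho(e)(\mu_i-e)}$ converges in distribution to $\mathrm{Sine}_1$.
\item For every $e\in(-2,2)$, in probability,
$$\max_\psi\Big|\,2^N\sum_{\sigma\in\mathcal Q_N}\psi(\sigma)^4-3\,\Big|\to0 .$$
The maximum is over the real normalized eigenvectors belonging to those $\mu_i$ with $|\mu_i-e|\le D^{-0.99}$.
\end{enumerate}
\end{theorem}

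The proof occupies Section~\ref{sec:proof}. A few remarks explain the scope of the statement.
\begin{enumerate}
\item The theorem covers a range of positive temperatures. By \cite{MW20} the paramagnet has energy density $-\Gamma\tanh(\beta\Gamma)$. The multiplet $k=\lfloor\alpha N\rfloor$ therefore lies at the thermal energy density given by $\tanh(\beta\Gamma)=1-2\alpha$. It contains exponentially many levels, and their spacing is of order $\sqrt{N/(2^ND)}$.
\item Every field above the critical one is allowed. Together with \cite{MW23}, this shows that the first-order transition at $\Gamma=\beta_c$ is also a transition of the low-energy spectrum from Poisson to Wigner--Dyson statistics.
\item The number $3$ is the fourth moment of a standard Gaussian variable. The eigenvectors thus occupy a positive fraction of the cube.
\item Perturbation theory alone does not give the result. The norm of $U$ is of order $N$, while the gaps of $\Gamma T$ equal $2\Gamma$. The corrections to the first-order matrix $\langle S|U|S'\rangle$ are smaller only by powers of $N$, which for $k\sim\alpha N$ is far above the level spacing. Moreover, this matrix is not a Wigner matrix. Its entries depend only on the symmetric difference $S\sd S'$, so that for $k\sim\alpha N$ a typical entry is repeated exponentially often.
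\end{enumerate}

\subsection{Comments and open problems}

\begin{enumerate}
\item For Anderson models, Poisson statistics in the localized regime is classical \cite{Min96}. GOE statistics is much harder to obtain, since there is only one random variable per site. The closest results known to us are due to Valk\'o and Vir\'ag \cite{VV14} and Sadel and Vir\'ag \cite{SV16}. They treat suitable sequences of long boxes with disorder tending to zero, for which a GOE-type matrix emerges from the transfer matrices. In Theorem~\ref{thm:main} the coupling is fixed and no geometry is tuned. For recent progress on delocalization on random regular graphs, see \cite{LL26}.

\item Universality for correlated matrices, as in \cite{EKS19}, requires decaying correlations and a non-degenerate covariance. Neither assumption is available for our effective matrix.

We do follow the three-step strategy of Erd\H os, Schlein and Yau \cite{EY17}, with the Dyson Brownian motion result of \cite{LSY19} as an input. Recursive moment estimates are taken from \cite{HKR18,LS18}, expansions in a lone index from \cite{EKY13,SX22}, and the Gaussian approximation from \cite{Cha09,NPR09}. A reduction to the low-lying eigenvectors of $T$ was already used in \cite{MW23}, at polynomial precision. The additional ingredients here are a reduction that is accurate below the level spacing, and the treatment of the correlations.

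\item The constant $\kappa$ produced by the proof is very small and has not been optimized. We expect the theorem to hold at least for all multiplets below the ground-state energy $-\beta_cN$ of $U$, but we do not prove this. Nor do we treat the centre of the spectrum, or the non-ergodic extended regime discussed in \cite{FFI19,BFSTV21}.
\end{enumerate}

\section{Proof}\label{sec:proof}

We first replace the multiplet by a $D\times D$ Gaussian matrix. We then show that the correlations of this matrix do not affect its local statistics.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The three assertions are contained in Corollaries~\ref{cor:ev} and~\ref{cor:vec} below.
\end{proof}

Throughout, $L:=2^N$, $\ell:=\lceil3\kappa N\rceil$, and $N$ is large. We choose $\kappa\le1/3000$ so small that
\begin{equation}\label{eq:kappa}
\Gamma(1-7\kappa)>\beta_c,\qquad \sum_{j<\ell}\binom Nj\le L^{1/100},\qquad K:=9^k\le D^{1/600}.
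\end{equation}
The last condition can be met because $D\ge(N/k)^k\ge\kappa^{-k}$. Note that $N\le D\le L^{1/100}$.

Constants hidden in $\lesssim$ and $\mathcal O$ do not depend on $N$ or $k$. We write $\|\cdot\|_r$ for the norm of $L^r(\mathbb P)$, and $\nabla$ for the gradient with respect to $g$. We use the Gaussian Poincar\'e inequality $\|Y-\E Y\|_r\le C_r\big\||\nabla Y|\big\|_r$, $r\ge2$.

The law of $H$ is invariant under permutations of the spins and under the translations $\sigma\mapsto(\sigma_j\tau_j)_j$. Such a translation multiplies $|S\rangle$ by $\tau_S$. We refer to these invariances as \emph{symmetry}.

\subsection{Reduction to a Gaussian matrix}

We lift the low-lying eigenvalues of $\Gamma T$ to the common value $E_*:=\Gamma(2\ell-N)<0$:
$$\widetilde T:=\max\{\Gamma T,E_*\},\qquad \widetilde H:=\widetilde T+U,\qquad H=\widetilde H-W .$$
The operator $W\ge 0$ is supported on the range of the projection $P$ onto the span of the $|S\rangle$ with $|S|<\ell$. Its eigenvalue at $|S|=j<\ell$ is $W_j=2\Gamma(\ell-j)$.

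\begin{lemma}\label{lem:lift}
With probability tending to one, $E_*-2\kappa\Gamma N\le\widetilde H\le2\Gamma N$.
\end{lemma}
\begin{proof}
By \eqref{eq:kappa} and a union bound, $\max|U|\le|E_*|$ with probability tending to one. This gives the upper bound.

Let $\Pi$ be the projection onto the sites with $U(\sigma)\le-\kappa\Gamma N$. By \cite[Lemmas 2.3 and 2.4]{MW20}, with probability tending to one the adjacency matrix of the edges touching these sites has norm $\mathcal O(\sqrt N)$. Hence $\|T\Pi\|\lesssim\sqrt N$. Since $\widetilde T^2\le\Gamma^2T^2$, also $\|\widetilde T\Pi\|\lesssim\sqrt N$.

Up to an error $\mathcal O(\sqrt N)$, the operator $\widetilde H$ is therefore the direct sum of $(1-\Pi)\widetilde H(1-\Pi)$ and $\Pi U$. On their respective subspaces these are bounded below by $E_*-\kappa\Gamma N$ and $E_*$.
\end{proof}

Fix a real, compactly supported Gevrey function $f$ of order less than $4/3$ with $f(x)=1/x$ on $[\kappa\Gamma,4\Gamma]$. Each $F\in\{f,f',f^2\}$ then has a representation
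\begin{equation}\label{eq:gevrey}
F(x)=\int\widehat F(\xi)e^{i\xi x}\,d\xi,\qquad|\widehat F(\xi)|\lesssim\exp(-|\xi|^{3/4}).
\end{equation}
Put $h:=(\widetilde H-E_*)/N$ and $u(E):=(E_*-E)/N$. On the event of Lemma~\ref{lem:lift},
\begin{equation}\label{eq:res}
f(h+u(E))=N(\widetilde H-E)^{-1}\quad\text{for all } E\in J:=[-(1+\kappa)\Gamma N,\;E_*-3\kappa\Gamma N].
\end{equation}
The left side is a smooth function of $g$ for all realizations. The next lemma shows that each single $g(\tau)$ has very little influence on it.

\begin{lemma}\label{lem:smooth}
Let $F\in\{f,f',f^2\}$ and $F_{SS'}:=\langle S|F(h+u)|S'\rangle$. The following hold uniformly in $u\in\mathbb R$ and in sets of size at most $\ell$.
\begin{enumerate}
\item $\E F_{SS'}=\delta_{SS'}F_{|S|}(u)$, where $F_j(u)=F(u)+\mathcal O(N^{-1})$ and $F_{j+1}(u)-F_j(u)=\mathcal O(N^{-3/2})$.
\item $\Var F_{SS'}=\big(F'(u)^2+\mathcal O(N^{-1/2})\big)/(NL)$. Moreover,
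$$\big\||\nabla F_{SS'}|\big\|_4\lesssim(NL)^{-1/2},\qquad\big\|\,\|\nabla^2F_{SS'}\|_{\mathrm{op}}\big\|_4\lesssim L^{-7/8}.$$
\item The variable $I(S_1,\dots,S_4):=L\sum_\sigma\prod_{\alpha=1}^4\langle\sigma|F(h+u)|S_\alpha\rangle$ satisfies $\Var I\lesssim L^{-7/8}$. Its mean is $F(u)^4+\mathcal O(N^{-1/2})$ if $S_1\sd S_2\sd S_3\sd S_4=\emptyset$, and zero otherwise.
\end{enumerate}
\end{lemma}
\begin{proof}
For $|S|\le\ell$ we have $h|S\rangle=N^{-1/2}g|S\rangle$. Thus $\E\langle S|h|S\rangle=0$ and $\E\|h|S\rangle\|^2=1/N$.

1. The form of the mean follows from symmetry. The estimate on $F_j$ follows from \eqref{eq:gevrey} and $|e^{ix}-1-ix|\le x^2/2$.

Let $S'=S\cup\{n\}$, and let $Z$ be multiplication by $\sigma_n$. Then $|S'\rangle=Z|S\rangle$ and $ZhZ=h+Y/N$, where $Y:=Z\widetilde TZ-\widetilde T$ satisfies $\|Y\|\le2\Gamma$ and $Y|S\rangle=0$. By Duhamel's formula,
$$\big\|(e^{i\xi ZhZ}-e^{i\xi h})|S\rangle\big\|\le\frac1N\int_0^{|\xi|}\big\|Y(e^{\pm i\xi'h}-1)|S\rangle\big\|\,d\xi'\le\frac{\Gamma\xi^2}N\,\big\|h|S\rangle\big\| .$$
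Averaging and integrating against $\widehat F$ bounds $F_{j+1}-F_j$.

2. Set $\varphi_S(\xi,\sigma):=\sqrt L\,\langle\sigma|e^{i\xi h}|S\rangle$. Again by Duhamel's formula,
\begin{equation}\label{eq:duh}
\frac{\partial\varphi_S(\xi,\sigma)}{\partial g(\tau)}=\frac i{\sqrt N}\int_0^\xi\langle\sigma|e^{i(\xi-\xi')h}|\tau\rangle\,\varphi_S(\xi',\tau)\,d\xi' .
\end{equation}
Fix $r\ge2$. By symmetry, $y(\xi):=\|\varphi_S(\xi,\sigma)-\sigma_S\|_r$ does not depend on $\sigma$, and $|\E\varphi_S(\xi,\sigma)-\sigma_S|\le|\xi|/\sqrt N$.

The matrix $|\langle\sigma|e^{i\xi h}|\tau\rangle|^2$ is doubly stochastic. Jensen's inequality and an average over $\sigma$ therefore give
$$\Big\|\Big(\sum_\tau|\langle\sigma|e^{i(\xi-\xi')h}|\tau\rangle|^2\,|\varphi_S(\xi',\tau)|^2\Big)^{1/2}\Big\|_r\le1+y(\xi').$$
The Poincar\'e inequality now yields $y(\xi)\le CN^{-1/2}\int_0^{|\xi|}(1+y)$. Hence $y(\xi)\le e^{C|\xi|/\sqrt N}-1$. We use this for $|\xi|\le N^{3/2}$, and the trivial bound $y\le2\sqrt L$ otherwise. With $r=16$ for the second estimate, this gives
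\begin{equation}\label{eq:phi}
y(\xi)\lesssim N^{-1/2}e^{|\xi|^{3/4}/4},\qquad\big\|\max_\sigma|\varphi_S(\xi,\sigma)|\big\|_{16}\lesssim L^{1/16}e^{|\xi|^{3/4}/4}.
\end{equation}
Products of two such bounds are integrable against $\widehat F$ times any polynomial. In particular,
$$\sqrt N\,L\,\frac{\partial F_{SS'}}{\partial g(\tau)}=i\int\widehat F(\xi)e^{i\xi u}\int_0^\xi\varphi_S(\xi-\xi',\tau)\,\varphi_{S'}(\xi',\tau)\,d\xi'\,d\xi$$
differs from $F'(u)\tau_S\tau_{S'}$ by $\mathcal O(N^{-1/2})$ in $L^4(\mathbb P)$. This proves the gradient bound. By the Poincar\'e inequality it also shows that $F_{SS'}-F'(u)N^{-1/2}\langle S|g|S'\rangle$ has variance $\mathcal O(N^{-2}L^{-1})$. The formula for the variance follows.

The Hessian is $(NL)^{-1}$ times an integral of the matrices
$$\big(\varphi_S(\xi_1,\sigma)\,\langle\sigma|e^{i\xi_2h}|\tau\rangle\,\varphi_{S'}(\xi_3,\tau)\big)_{\sigma,\tau}$$
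and of their transposes, over $\xi_1+\xi_2+\xi_3=\xi$ with all $\xi_\alpha$ of the same sign. Their norms are at most $\max|\varphi_S|\max|\varphi_{S'}|$, so \eqref{eq:phi} gives the claim.

3. By \eqref{eq:phi}, the variable $\phi_\alpha(\sigma):=\sqrt L\langle\sigma|F(h+u)|S_\alpha\rangle$ equals $F(u)\sigma_{S_\alpha}+\mathcal O(N^{-1/2})$ in every $L^r(\mathbb P)$. Together with symmetry, this gives the mean of $I=L^{-1}\sum_\sigma\phi_1\phi_2\phi_3\phi_4$.

By \eqref{eq:duh} and unitarity, differentiating $\phi_1$ contributes to $|\nabla I|$ at most an integral of $L^{-1}\max|\varphi_{S_1}|\cdot\|\phi_2\phi_3\phi_4\|_{\ell^2}$. This is $\mathcal O(L^{-1+1/16+1/2})$ in $L^2(\mathbb P)$. The other three terms are bounded in the same way.
\end{proof}

From now on $a,b,c,x,y,p,q$ denote $k$-element sets when they appear as indices. We identify $\mathbb R^D$ with the real span of the vectors $|a\rangle$.

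\begin{proposition}\label{prop:red}
There are $E_k,w_k$ as in Theorem~\ref{thm:main} and a centred real symmetric $D\times D$ matrix $M=M(g)$ with the following properties.
\begin{enumerate}
\item $\E M_{ab}M_{xy}=0$ unless $a\sd b=x\sd y$. Moreover, $\E M_{ab}^2=(1+o(1))/D$ uniformly, and $\sum_b\E M_{ab}^2=1$.
\item $\big\||\nabla M_{ab}|\big\|_4\lesssim1$ and $\big\|\,\|\nabla^2M_{ab}\|_{\mathrm{op}}\big\|_4\lesssim L^{-1/3}$.
\item With probability tending to one, each $\mu_i$ is within $L^{-0.4}$ of the $i$th eigenvalue of $M$. In addition, every real eigenvector of $H$ belonging to $\mu_i$ is proportional to
$$f(h+u(E_k))\,v+\mathcal O(L^{-0.46}),$$
where $v\in\mathbb R^D$ is a unit vector with $\|(M-\mu_i)v\|\le L^{-0.4}$, and the error is measured in $\ell^2(\mathcal Q_N)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $B(E):=Pf(h+u(E))P$. By Lemma~\ref{lem:smooth} its mean is diagonal. For $E\in J$, the entry at $|S|=j$ satisfies
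$$N/b_j(E)=E_*-E+\mathcal O(1),\qquad Nb_j'(E)=u(E)^{-2}+\mathcal O(N^{-1}).$$
Here $u(E)$ is bounded away from $0$ and $\infty$. So there is a unique $E_k\in J$ with $N/b_k(E_k)=W_k$, and $E_k=\Gamma(2k-N)+\mathcal O(1)$.

The bound on $F_{j+1}-F_j$ gives
$$W_j-N/b_j(E_k)=(k-j)\big(2\Gamma+\mathcal O(N^{-1/2})\big).$$
For $j\ne k$, the number $b_j(E_k)-N/W_j$ therefore has the sign of $k-j$, and its modulus is $\gtrsim1/N$.

Let $B^\circ:=B(E_k)-\E B(E_k)$ and $b':=b_k'(E_k)$. Define
$$M_{ab}:=-\frac{B^\circ_{ab}}{b'w_k},\qquad w_k^2:=(b')^{-2}\sum_b\Var B^\circ_{ab}.$$
By symmetry, $w_k$ does not depend on $a$. A translation multiplies $M_{ab}$ by $\tau_a\tau_b$, which gives the vanishing of the covariances. The asymptotics of $w_k$ and the rest of assertions 1 and 2 follow from Lemma~\ref{lem:smooth}, since $(b'w_k)^{-1}\lesssim\sqrt{NL/D}$.

By Lemma~\ref{lem:smooth} and \eqref{eq:kappa}, both $B^\circ$ and $B'(E_k)-\E B'(E_k)$ have mean square Hilbert--Schmidt norm $\mathcal O(L^{-0.98})$. We may thus restrict to the event on which their norms are at most $L^{-0.48}$ and \eqref{eq:res} holds.

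By the Birman--Schwinger principle, the number of eigenvalues of $H$ below $E\in J$ equals the number of positive eigenvalues of $A(E):=B(E)-NW^{-1}$ on the range of $P$. For $|\zeta|\le L^{-0.47}$, Taylor's formula gives
$$A(E_k+\zeta)=\operatorname{diag}\big(b_j(E_k)-N/W_j+\zeta b_j'(E_k)\big)+B^\circ+\mathcal O(L^{-0.94}).$$
The block of this matrix on the sets with $|S|\ne k$ has exactly $n_k$ positive eigenvalues, and its inverse has norm $\mathcal O(N)$. The off-diagonal blocks are $\mathcal O(L^{-0.48})$. The Schur complement on $\mathbb R^D$ is therefore
\begin{equation}\label{eq:schur}
b'(\zeta-w_kM)+\mathcal O(L^{-0.94})=b'w_k\big(\zeta/w_k-M+\mathcal O(L^{-0.42})\big).
\end{equation}
Inertia is additive under Schur complements. Since $\|w_kM\|\lesssim NL^{-0.48}$, the allowed range of $\zeta$ covers the whole spectrum of $w_kM$. This proves the claim on the eigenvalues.

Finally, let $H\psi=\lambda\psi$ with $\lambda=E_k+w_k\mu_i$, and put $y:=W\psi$. Then $N\psi=f(h+u(\lambda))y$ and $A(\lambda)y=0$. Rescale so that the component $v$ of $y$ in $\mathbb R^D$ is a unit vector. Then $\|y-v\|\lesssim NL^{-0.48}$, and $v$ lies in the kernel of \eqref{eq:schur}. Replacing $u(\lambda)$ by $u(E_k)$ costs $\mathcal O(L^{-0.47})$.
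\end{proof}

\begin{lemma}\label{lem:clt}
Let $X$ be the centred Gaussian matrix with the same covariance as $M$. Let $\Phi$ be a bounded $C^2$ function of a real symmetric matrix, with bounded gradient and with second partial derivatives $\mathcal O(D^{10})$. Then $|\E\Phi(M)-\E\Phi(X)|\lesssim D^{-10}$.
\end{lemma}
\begin{proof}
Let $g'$ be an independent copy of $g$, and set
$$\gamma_{ab,xy}:=\int_0^1\nabla M_{ab}\big(sg+\sqrt{1-s^2}\,g'\big)\cdot\nabla M_{xy}(g)\,ds .$$
The Gaussian covariance formula gives $\E\gamma_{ab,xy}=\E M_{ab}M_{xy}$. For $X$ independent of $g,g'$, it also gives
$$\frac d{d\theta}\E\Phi\big(\sqrt\theta M+\sqrt{1-\theta}X\big)=\frac12\sum_{a,b,x,y}\E\big[(\gamma_{ab,xy}-\E\gamma_{ab,xy})\,\partial_{ab}\partial_{xy}\Phi\big].$$
By Proposition~\ref{prop:red} and the Poincar\'e inequality in $(g,g')$, we have $\|\gamma-\E\gamma\|_2\lesssim L^{-1/3}$. The derivative is thus $\mathcal O(D^{14}L^{-1/3})$, and $L\ge D^{100}$.
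\end{proof}

\subsection{Local law}

\begin{definition}
A centred real symmetric Gaussian matrix $X$, indexed by the $k$-element sets, is \emph{admissible} if its covariance $C(a,b,x,y):=\E X_{ab}X_{xy}$ vanishes unless $a\sd b=x\sd y$, and if its variances $s_{ab}$ satisfy
$$\tfrac14\le Ds_{ab}\le4,\qquad\Big|\sum_bs_{ab}-1\Big|\le D^{-1/2}.$$
\end{definition}

The matrix $X$ of Lemma~\ref{lem:clt} is admissible. All estimates in this and the next subsection are uniform over admissible matrices.

Clearly $|C|\le4/D$. We need two counting bounds:
\begin{align}
\#\{(c,x,y):a\sd c=x\sd y\}&\le KD\qquad\text{for all }a,\label{eq:c1}\\
\#\{(x,y):x\sd y=a\sd b\}&\le2\kappa D\qquad\text{for }a\ne b.\label{eq:c2}
\end{align}
The left side of \eqref{eq:c1} does not depend on $a$. Its sum over $a$ is the mean of $(\sum_a\sigma_a)^4$ over the cube, which is at most $9^kD^2$ by Bonami's inequality \cite{Bon70}. In \eqref{eq:c2}, the set $x$ determines $y$ and must contain half of $a\sd b$. By Markov's inequality, at most a fraction $2k/N$ of all $x$ do so.

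Let $m=m(z)$ be the Stieltjes transform of $\varrho$. It satisfies $1+zm+m^2=0$ and $|m|\le1$. Set
$$G:=(X-z)^{-1},\qquad R:=G-m,\qquad\Lambda:=\max_{a,b}|R_{ab}|,\qquad\cS[A]_{ay}:=\sum_{c,x}C(a,c,x,y)A_{cx}.$$
Note that $\cS[1]-1$ is diagonal and of size at most $D^{-1/2}$.

Let $\partial^{ac}$ denote the derivative in the direction of the symmetric matrix $C(a,c,\cdot,\cdot)$. Then
\begin{equation}\label{eq:der}
\E[X_{ac}\Phi]=\E[\partial^{ac}\Phi],\qquad\partial^{ac}G_{pq}=-\sum_{x,y}C(a,c,x,y)\,G_{px}G_{yq}.
\end{equation}
Since $R=-m(XG+mG)$, we obtain for smooth functions $\Phi$ of $X$
\begin{equation}\label{eq:ibp}
\E[R_{ab}\Phi]=m\,\E\big[(\cS[R]G)_{ab}\Phi\big]+m^2\big(\cS[1]_{aa}-1\big)\E[G_{ab}\Phi]-m\sum_c\E\big[G_{cb}\,\partial^{ac}\Phi\big].
\end{equation}

\begin{lemma}\label{lem:local}
Fix $\varepsilon>0$ and $n\in\mathbb N$. With probability $1-\mathcal O(D^{-n})$,
$$\Lambda\le\Lambda_0:=D^{-1/60}\qquad\text{for all $z$ with }\ |\re z|\le2-\varepsilon,\quad D^{-19/20}\le\im z\le D .$$
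\end{lemma}
\begin{proof}
Let $\Theta:=R-m^2\cS[R]$. We first show that
\begin{equation}\label{eq:stab}
\Lambda\lesssim\max_{a,b}|\Theta_{ab}|.
\end{equation}
The off-diagonal entries of $\cS[R]$ involve only off-diagonal entries of $R$. By \eqref{eq:c2}, their coefficients have total weight at most $8\kappa<1/2$. This proves \eqref{eq:stab} off the diagonal.

On the diagonal, $r_a:=R_{aa}$ satisfies $\Theta_{aa}=r_a-m^2\sum_cs_{ac}r_c$. Write $\operatorname{osc}r:=\max|r_a-r_b|$. Since $s_{ac}\ge1/(4D)$,
$$\operatorname{osc}r\le2\max|\Theta_{aa}|+\tfrac34\operatorname{osc}r+\mathcal O(D^{-1/2}\Lambda).$$
Moreover, $(1-m^2)r_a=\Theta_{aa}+\mathcal O(\operatorname{osc}r+D^{-1/2}\Lambda)$. As $|1-m^2|\gtrsim1$ on our domain, \eqref{eq:stab} follows.

Next, recall that $K\le\Lambda_0^{-1/10}$. We claim that on the event $\Lambda\le2\Lambda_0$,
\begin{equation}\label{eq:three}
|(\cS[R]R)_{ab}|\lesssim\Lambda_0^{1.9},\qquad\sum_c|G_{cb}|\,|\partial^{ac}G_{pq}|\lesssim\Lambda_0^{2.9}.
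\end{equation}
The first bound is immediate from \eqref{eq:c1}. For the second, insert \eqref{eq:der}. The triples with $c\ne b$, $x\ne p$ and $y\ne q$ contribute $\mathcal O(K\Lambda_0^3)$, by \eqref{eq:c1}. If one of $c,x,y$ is fixed, the other two determine each other. The Cauchy--Schwarz inequality and the identity $\sum_x|G_{px}|^2=\im G_{pp}/\im z$ then bound the contribution by $\mathcal O(1/(D\im z))=\mathcal O(\Lambda_0^3)$.

Let $\vartheta_0$ be a smooth function with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
$$\vartheta:=\vartheta_0\Big(\sum_{p,q}|R_{pq}/\Lambda_0|^{1200}\Big).$$
Then $\vartheta=1$ if $\Lambda\le\Lambda_0^{1.1}$, and $\Lambda\le2\Lambda_0$ on the support of $\vartheta$. On this support, H\"older's inequality gives $\sum|R_{pq}/\Lambda_0|^{1199}\le2\Lambda_0^{-0.1}$. Also, $\Theta_{ab}$ is a linear combination of entries of $R$ with total weight at most $5$. Hence \eqref{eq:three} implies, on the same support,
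$$\sum_c|G_{cb}|\,|\partial^{ac}\vartheta|\lesssim\Lambda_0^{1.8},\qquad\sum_c|G_{cb}|\,|\partial^{ac}\Theta_{ab}|\lesssim\Lambda_0^{2.9}.$$

We now use \eqref{eq:ibp} with $\Phi=\vartheta^{2j}\,\overline{\Theta_{ab}}\,|\Theta_{ab}|^{2j-2}$, for fixed $j\ge 2$. We write $m\cS[R]G=m^2\cS[R]+m\cS[R]R$ and move the first summand to the left side. For $\alpha:=\|\vartheta\Theta_{ab}\|_{2j}$ this yields
$$\alpha^{2j}\lesssim\alpha^{2j-1}\Lambda_0^{1.8}+\alpha^{2j-2}\Lambda_0^{2.9}.$$
Thus $\alpha\lesssim\Lambda_0^{1.45}$.

Take $j$ large, and apply Markov's inequality and a union bound over $a,b$ and over a grid of mesh $D^{-3}$ in the domain. By \eqref{eq:stab}, with probability $1-\mathcal O(D^{-n})$ the implication
$$\Lambda\le\Lambda_0^{1.1}\quad\Longrightarrow\quad\Lambda\le\Lambda_0^{1.3}$$
holds at all grid points. At $\im z=D$ we have $\Lambda\le2/D$. Since $\Lambda$ is $2D^2$-Lipschitz in $z$, the bound propagates through the grid and to the whole domain.
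\end{proof}

\subsection{Cancellation of the correlations}

For the rest of the paper we fix $e\in(-2,2)$ and put
$$d:=D^{1/20},\qquad\eta:=d/D,\qquad z:=e+i\eta .$$
A \emph{monomial of degree $n$} is a product of $n$ entries of $R$ or $\overline R$. An index is \emph{lone} if it occurs exactly once among the $2n$ indices of the monomial.

\begin{lemma}\label{lem:lone}
The expectation of a monomial of degree at most four with a lone index is $\mathcal O(D^{-9/10})$.
\end{lemma}
\begin{proof}
Let $A_n$ be the largest modulus of the expectation of a monomial of degree $n$ with a lone index. By Lemma~\ref{lem:local} and $\|G\|\le D$, every monomial of bounded degree $n$ has absolute mean $\mathcal O(\Lambda_0^n)$. In particular, $A_{60}\lesssim1/D$. We claim that for $1\le n<60$,
\begin{equation}\label{eq:rec}
A_n\le(24\kappa n+D^{-1/2})A_n+4nKA_{n+1}+\mathcal O(1/D).
\end{equation}
Since $24\kappa n\le0.48$, iterating \eqref{eq:rec} gives $A_n\lesssim K^{60}/D\le D^{-9/10}$.

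To prove \eqref{eq:rec} we may assume, by conjugation and the symmetry of $R$, that the monomial is $R_{ab}\Phi$ with $a$ lone. Call $b$ and the indices in $\Phi$ \emph{old}. Thus $a$ is not old.

Apply \eqref{eq:ibp}. Its second term is at most $D^{-1/2}A_n$, because $G_{ab}=R_{ab}$. The other terms are, up to factors of modulus at most one, sums over triples $(c,x,y)$ with coefficient $C(a,c,x,y)$. The summands are the expectations of
\begin{equation}\label{eq:terms}
R_{cx}G_{yb}\,\Phi\qquad\text{and}\qquad G_{cb}G_{px}G_{yq}\,\Phi' .
\end{equation}
The second type occurs once for each of the $n-1$ factors $R_{pq}$ of $\Phi$, and $\Phi'$ denotes the product of the other factors. If the factor is $\overline{R_{pq}}$, then $G_{px}G_{yq}$ is conjugated.

Call a triple \emph{good} if one of $c,x,y$ is not old and differs from the other two. Since $a\sd c=x\sd y$, there are two cases.
\begin{itemize}
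\item One of $c,x,y$ equals $a$ and the other two coincide. The triple is good unless $c=x=y=a$.
\item The sets $a,c,x,y$ are distinct. The triple is good unless $c,x,y$ are all old.
\end{itemize}
So only $\mathcal O(1)$ triples are not good, and they contribute $\mathcal O(1/D)$.

For good triples, insert $G=R+m$ into \eqref{eq:terms}. Each choice of $m$ forces one of $c,x,y$ to equal a given old index. The distinguished index of a good triple cannot be forced in this way, so it is lone in the resulting monomial. We sort the terms by the number of times $m$ is chosen.
\begin{itemize}
\item If $m$ is not chosen, the degree is $n+1$. By \eqref{eq:c1}, each of the $n$ sums has total weight at most $4K$.
\item If $m$ is chosen once, the degree is $n$. There are at most $3n$ such choices. The forced index differs from $a$, so each has total weight at most $8\kappa$ by \eqref{eq:c2}.
\item If $m$ is chosen at least twice, the triple is determined. These terms contribute $\mathcal O(1/D)$.
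\end{itemize}
This proves \eqref{eq:rec}.
\end{proof}

Let $\mathcal D$ be the set of quadruples $(a,b,x,y)$ of distinct sets with $a\sd b=x\sd y$. By \eqref{eq:c1}, $|\mathcal D|\le KD^2$. A \emph{defect tensor} is a non-random real function $\cK$ on quadruples with $|\cK|\le4/D$, supported on $\mathcal D$ and on the constant quadruples $(a,a,a,a)$. We also regard $\cK$ as a $4$-linear form on $\mathbb R^D$.

Let $\nu_i$ and $v_i$ be the eigenvalues and real orthonormal eigenvectors of $X$. Put
$$\omega(\nu):=\frac{\eta^2}{|\nu-z|^2},\qquad\omega_i:=\omega(\nu_i),\qquad Y_{ax}:=\sum_{b,y}\cK(a,b,x,y)\,G_{by}.$$
We measure the size of $\cK$ on the eigenvectors near $e$ by
$$Z_4:=\sum_{i,j,i',j'}\omega_i\omega_j\omega_{i'}\omega_{j'}\,\cK(v_i,v_j,v_{i'},v_{j'})^2,\qquad Z_2:=\sum_{i,j}\omega_i\omega_j\,|\langle v_i,Yv_j\rangle|^2 .$$

\begin{corollary}\label{cor:Z}
For every defect tensor, $\E Z_4\lesssim\eta^4D^{5/4}$ and $\E Z_2\lesssim\eta^2D^{5/4}$.
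\end{corollary}
\begin{proof}
Since $\omega(X)=\eta\im G$, summing over the eigenvectors gives
\begin{align}
Z_4&=\eta^4\sum_{\mathbf a,\mathbf b}\cK(\mathbf a)\cK(\mathbf b)\prod_{\alpha=1}^4\im G_{a_\alpha b_\alpha},\label{eq:Z4}\\
Z_2&=\eta^2\sum_{\mathbf a,\mathbf b}\cK(\mathbf a)\cK(\mathbf b)\,\im G_{a_1b_1}\,\im G_{a_3b_3}\,G_{a_2a_4}\overline{G_{b_2b_4}},\notag
\end{align}
where $\mathbf a,\mathbf b$ run over quadruples.

Suppose that one of the eight indices occurs only once. Expanding $G=R+m$ then produces only monomials with a lone index, so the expectation of the product is $\mathcal O(D^{-9/10})$. Otherwise, either $\mathbf b$ is a permutation of $\mathbf a\in\mathcal D$, or both quadruples are constant. There are $\mathcal O(KD^2)$ such pairs, and for them the expectation is $\mathcal O(1)$. Both sums therefore have mean $\mathcal O(K^2D^{2-9/10}+K)=\mathcal O(D^{5/4})$.
\end{proof}

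\subsection{Comparison with the GOE}

Let $X^{\mathrm{GOE}}$ be a GOE matrix with variances $(1+\delta_{ab})/D$. We use the following result of Landon, Sosoe and Yau.

\begin{theorem}[{\cite[Theorem 2.2]{LSY19}}]\label{thm:LSY}
Let $V$ be a non-random real symmetric $D\times D$ matrix with $\|V\|\le D^C$, and let $m_V(\zeta):=D^{-1}\tr(V-\zeta)^{-1}$. Suppose that for some constants $c,C>0$,
$$c\le\im m_V(\zeta)\le C\qquad\text{for }\ |\re\zeta-e|\le\gamma,\quad\eta\le\im\zeta\le10,$$
where $\eta\ge D^{-1+c}$ and $\gamma\le D^{-c}$. Let $D^c\eta\le t\le D^{-c}\gamma^2$, and let $\varrho_t$ be the density of the free convolution of the spectral measure of $V$ with the semicircle law of variance $t$. Then the correlation functions of $V+\sqrt t\,X^{\mathrm{GOE}}$, centred at $e$ and rescaled by $D\varrho_t(e)$, converge weakly to those of $\mathrm{Sine}_1$.
\end{theorem}

Since $\mathrm{Sine}_1$ is determined by its correlation functions, this implies convergence in distribution.

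Fix $0\le\phi\in C_c^\infty(\mathbb R)$ and set
$$\Phi(X):=\exp\big(-\tr\chi(X)\big),\qquad\chi(\nu):=\phi\big(D\varrho(e)(\nu-e)\big).$$

\begin{proposition}\label{prop:goe}
For the matrix $X$ of Lemma~\ref{lem:clt}, $\E\Phi(X)$ converges to the Laplace functional of $\mathrm{Sine}_1$ at $\phi$.
\end{proposition}
\begin{proof}
The diagonal part $X^{\rm d}$ and the off-diagonal part $X^{\rm o}$ of $X$ are independent. Let $X'$ be an independent symmetric Gaussian matrix with independent entries, of variance $s_{ab}$ off the diagonal and $1/D$ on it. Put
$$X_\theta:=X^{\rm d}+\sqrt{1-\theta}\,X^{\rm o}+\sqrt\theta\,X',\qquad0\le\theta\le t:=d^2/D .$$
All these matrices are admissible.

\emph{The endpoint.} Since $s_{ab}\ge1/(2D)$, the matrix $X_t$ has the law of $V+\sqrt{t/2}\,X^{\mathrm{GOE}}$ with an independent admissible $V$. By Lemma~\ref{lem:local}, with probability tending to one $V$ satisfies the hypotheses of Theorem~\ref{thm:LSY} with $\gamma=D^{-1/4}$.

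To identify the density, consider the disc with centre $e+\frac t2m(e+i0)$ and radius $\frac t4\im m(e+i0)$. On it, $m_V=m(e+i0)+o(1)$ by Lemma~\ref{lem:local}. Hence $\zeta\mapsto e+\frac t2m_V(\zeta)$ maps the disc to itself and has a fixed point $\zeta_0$ there. By subordination \cite{Bia97},
$$\varrho_{t/2}(e)=\pi^{-1}\im m_V(\zeta_0)=\varrho(e)+o(1).$$
Conditioning on $V$, we conclude that $\E\Phi(X_t)$ has the asserted limit.

\emph{The interpolation.} The $\theta$-derivative of the covariance of $X_\theta$ is a defect tensor $\cK$. It equals $-C$ on $\mathcal D$ and $1/D$ on the constant quadruples. Let $\nu_i,v_i,Z_2,Z_4$ now refer to $X_\theta$, and abbreviate $\cK_{iji'j'}:=\cK(v_i,v_j,v_{i'},v_{j'})$. Gaussian interpolation and second-order perturbation theory for $\tr\chi$ give
\begin{equation}\label{eq:gft}
2\frac d{d\theta}\E\Phi(X_\theta)=\E\Big[\Phi(X_\theta)\sum_{i,j}\Big(\chi'(\nu_i)\chi'(\nu_j)\,\cK_{iijj}-\frac{\chi'(\nu_i)-\chi'(\nu_j)}{\nu_i-\nu_j}\,\cK_{ijij}\Big)\Big].
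\end{equation}
The quotient is read as $\chi''(\nu_i)$ when $\nu_i=\nu_j$.

Let $\mathcal I$ be the set of $i$ with $\nu_i\in\operatorname{supp}\chi$. For these $i$ we have $|\nu_i-e|\le\eta/2$ and $\omega_i\ge1/2$. Hence
$$|\mathcal I|\le2\mathcal N,\qquad\mathcal N:=\sum_j\omega_j=\eta\im\tr G,$$
and $\|\mathcal N\|_2\lesssim d$ by Lemma~\ref{lem:local}. We have $|\chi'|\lesssim D$ and $|\chi''|\lesssim D^2$. By the Cauchy--Schwarz inequality, all terms in \eqref{eq:gft} with $i,j\in\mathcal I$ together are $\mathcal O(D^2\mathcal N\sqrt{Z_4})$.

The summands vanish if neither index is in $\mathcal I$, and $\cK_{ijij}=\cK_{jiji}$. It therefore remains to bound
$$\sum_{i\in\mathcal I}\sum_jq_i(\nu_j)\,\cK_{ijij},\qquad q_i(\nu):=\frac{\chi'(\nu)-\chi'(\nu_i)}{\nu-\nu_i}.$$
We use the identity
$$\frac1{\nu-\nu_i}=\re\frac1{\nu-z}+\frac{\nu_i-e}\eta\im\frac1{\nu-z}+\frac{|\nu_i-z|^2}{(\nu-\nu_i)|\nu-z|^2}.$$
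Let $\tilde q_i(\nu)$ be $-\chi'(\nu_i)$ times the sum of the first two terms on the right. Then
$$|q_i(\nu)-\tilde q_i(\nu)|\lesssim D^2\,\omega(\nu)^{3/2}\qquad\text{for all }\nu .$$
For $|\nu-e|\ge\eta$ this follows from the identity, since $\chi'(\nu)=0$ and $1/\eta\le D$. For $|\nu-e|\le\eta$, both $q_i$ and $\tilde q_i$ are $\mathcal O(D^2)$.

The contribution of $q_i-\tilde q_i$ is consequently at most a constant times
$$D^2\Big(\sum_{i\in\mathcal I}\sum_j\omega_j\Big)^{1/2}\Big(\sum_{i,j}\omega_i^2\omega_j^2\,\cK_{ijij}^2\Big)^{1/2}\lesssim D^2\mathcal N\sqrt{Z_4}.$$
Since $\sum_j\cK_{ijij}/(\nu_j-z)=\langle v_i,Yv_i\rangle$, the contribution of $\tilde q_i$ is at most a constant times
$$D\sum_{i\in\mathcal I}|\langle v_i,Yv_i\rangle|\lesssim D\sqrt{\mathcal NZ_2}.$$

By Corollary~\ref{cor:Z}, the derivative \eqref{eq:gft} is therefore
$$\mathcal O\big(D^2d\,\eta^2D^{5/8}+D\,d^{1/2}\eta\,D^{5/8}\big)=\mathcal O(d^3D^{5/8}).$$
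Integrating up to $t$ gives $|\E\Phi(X_t)-\E\Phi(X)|\lesssim d^5D^{-3/8}=D^{-1/8}$.
\end{proof}

It remains to transfer these results to the QREM.

\begin{corollary}\label{cor:ev}
Assertions 1 and 2 of Theorem~\ref{thm:main} hold.
\end{corollary}
\begin{proof}
For fixed $\zeta$ with $|\re\zeta|<1$ and $\im\zeta>0$, apply Lemma~\ref{lem:clt} to the function $|D^{-1}\tr(X-\zeta)^{-1}-m(\zeta)|^2$. Together with Lemma~\ref{lem:local}, this gives the semicircle law for $M$.

The second derivatives of $\Phi$ are $\mathcal O(D^3)$. By Lemma~\ref{lem:clt} and Proposition~\ref{prop:goe}, $\E\Phi(M)$ converges to the Laplace functional of $\mathrm{Sine}_1$.

By Proposition~\ref{prop:red}, with probability tending to one the eigenvalues of $M$ differ from the $\mu_i$ by at most $L^{-0.4}\le D^{-40}$. Both statements therefore carry over to the $\mu_i$.
\end{proof}

\begin{corollary}\label{cor:vec}
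Assertion 3 of Theorem~\ref{thm:main} holds.
\end{corollary}
\begin{proof}
Let $u:=u(E_k)$, and let $\psi$ and $v$ be related as in Proposition~\ref{prop:red}. All errors below are uniform in $\psi$, and $o(1)$ means convergence to zero in probability.

Lemma~\ref{lem:smooth} for $F=f^2$ gives $\|f(h+u)v\|^2=f(u)^2+o(1)$. Since the $\ell^4$ norm is bounded by the $\ell^2$ norm, the error $\mathcal O(L^{-0.46})$ in Proposition~\ref{prop:red} is negligible compared with $L^{-1/4}$. It thus suffices to show that
$$Q:=f(u)^{-4}\sum_{a,b,x,y}I(a,b,x,y)\,v_av_bv_xv_y=3+o(1),$$
where $I$ is defined with $F=f$.

By Lemma~\ref{lem:smooth}, $\E\sum|I-\E I|\lesssim D^4L^{-7/16}\to0$. So we may replace $I$ by its mean. The quadruples made of two pairs then contribute $3-2\sum_av_a^4+o(1)$, and all other nonzero terms come from $\mathcal D$. Hence
$$Q=3+D\,\cK(v,v,v,v)+o(1),$$
where $\cK$ is the defect tensor that equals $\E I/(Df(u)^4)$ on $\mathcal D$ and $-2/D$ on the constant quadruples.

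We have $\|(M-e)v\|\le D^{-0.99}+L^{-0.4}\le\eta$. Therefore $v=\omega(M)^{1/2}v'$ with $\|v'\|^2\le2$. By the Cauchy--Schwarz inequality,
$$|\cK(v,v,v,v)|\le4\sqrt{Z_4(M)}.$$
By \eqref{eq:Z4}, the function $Z_4$ satisfies the hypotheses of Lemma~\ref{lem:clt}. Corollary~\ref{cor:Z} then yields
$$D^2\,\E Z_4(M)\lesssim d^4D^{-3/4}+D^{-8}\to0,$$
which completes the proof.
\end{proof}

\end{document}
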